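\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fp}{\mathfrak p}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}

\theoremstyle{definition}
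\newtheorem{Theorem}{Theorem}
\newtheorem{conj}{Conjecture}

\numberwithin{equation}{section}

\title[Components of the PRA graph of $\PSL(2,q)$ on pairs]
{The Components of the Product Replacement Graph of $\PSL(2,q)$ on Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The product replacement graph on the generating pairs of $\PSL(2,q)$
is disconnected, and McCullough and Wanderley conjectured that its
components are classified by the commutator. We prove their
conjectures for all sufficiently large prime powers $q$, in every
characteristic. We also prove Baragar's conjecture that the Markoff
graph modulo $p$ is connected for every prime $p$. The main tool is
the action of the absolute Galois group on generating pairs, which we
compute in terms of Gauss sums.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

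\section{Introduction}

\subsection{The product replacement graph}
Let $G$ be a finite group. The vertices of the \emph{extended product
replacement graph} $\tilde\Gamma_k(G)$ are the generating $k$-tuples
of $G$. Its edges are the Nielsen moves, which multiply one entry by
another, invert an entry, or exchange two entries. The connected
components are called \emph{Nielsen classes}. They are the orbits of
$\Aut(F_k)$ on the epimorphisms $F_k\to G$, and the orbits of
$\Aut(G)$ on the set of components are the \emph{$T_k$-systems}
of~\cite{NN}. The product replacement algorithm is a random walk that
never leaves the component in which it starts, so one would like to
know what the components are (see~\cite{P}).

\subsection{Three or more generators}
Wiegold's conjecture predicts a single component when $G$ is simple
and $k\geq3$. For $G=\PSL(2,q)$ this was proved by Gilman~\cite{Gi}
for prime $q$, by Evans~\cite{E} for even $q$, and by
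Garion~\cite{Ga} for odd $q$ and $k\geq4$. See~\cite{AG,Ha} for groups
of higher rank. Here we study the remaining value $k=2$, for which the
answer is of a different kind.

\subsection{Generating pairs}
A Nielsen move replaces the commutator $[A,B]$ of a pair by a
conjugate of $[A,B]^{\pm1}$. The union of these two conjugacy classes
is the \emph{Higman invariant} of the pair. Guralnick and
Pak~\cite{GP} used it to show that the number of $T_2$-systems of
$\PSL(2,p)$ is unbounded. McCullough and Wanderley~\cite{MW} proposed
that there is no other invariant.

\begin{conj}\label{c:MW} \textbf{(McCullough--Wanderley).}
Let $q\geq 13$. Generating pairs of $\SL(2,q)$ with the same Higman
invariant are Nielsen equivalent.
\end{conj}

They also gave a version for $T_2$-systems and a version for traces.
If $(x,y,z)=(\tr A,\tr B,\tr AB)$ and $\ell=\tr[A,B]$, then $(x,y,z)$
is a point of
\[
 X_\ell=\{(x,y,z)\in\F_q^3:\ x^2+y^2+z^2-xyz-2=\ell\}.
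\]
Call the point \emph{generating} if $\langle A,B\rangle=\SL(2,q)$.
Nielsen moves act on $X_\ell$ through the permutations of the
coordinates and the Vieta involutions, such as $z\mapsto xy-z$. The
version for traces says that they act transitively on the generating
points. For $\ell=-2$ and $q$ prime one obtains, after scaling, an
older problem~\cite{Ba,BGS}.

\begin{conj}\label{c:Ba} \textbf{(Baragar).}
For every prime $p$, the permutations and the Vieta involutions act
transitively on the non-zero solutions of $x^2+y^2+z^2=3xyz$ in $\F_p$.
\end{conj}

To our knowledge, the following is what was known.

\begin{prop}
\leavevmode
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item Conjecture~\ref{c:MW} holds for $q\leq101$, and for $q=2^e$ when
$q-1$ and $(q+1)/3$ are both prime.
\item Conjecture~\ref{c:MW} holds when $q$ is a prime and $q^2-1$ is
not divisible by a certain explicit integer.
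\item Conjecture~\ref{c:Ba} holds for $p<10^6$ and for
$p>3.45\cdot10^{392}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is in~\cite{MW}, and (b) is due to Martin~\cite{M}. In (c),
the small primes were checked by computer~\cite{Br,CL}. For large
primes, Chen~\cite{Ch} proved the conjecture by combining a congruence
for the orbit sizes with the giant orbit found by Bourgain, Gamburd
and Sarnak~\cite{BGS}. The numerical bound is from~\cite{EFLMT}.
\end{proof}

\subsection{Results}
We determine the components for all but finitely many $q$. Note that a
generating pair of $\PSL(2,q)$ lifts to generating pairs of
$\SL(2,q)$, and that all the lifts have the same commutator.

\begin{Theorem}\label{main}
There is a constant $q_0$ such that Conjecture~\ref{c:MW} holds for
every prime power $q=p^e\geq q_0$. For these $q$, two generating pairs
of $\PSL(2,q)$ lie in the same component of $\tilde\Gamma_2(\PSL(2,q))$
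if and only if their lifts have the same Higman invariant. The number
of components is $q$ if $q\equiv1\pmod 4$, and $q-1$ otherwise. The
number of $T_2$-systems is
\[
 \frac1e\sum_{d\mid e}\varphi(e/d)\,p^d-1 .
\]
\end{Theorem}

Let $\Lambda\cong\SL(2,\Z)$ be the subgroup of index two in
$\Out(F_2)$ that preserves orientation. Theorem~\ref{main} is a
consequence of the version for traces.

\begin{Theorem}\label{traces}
There is a constant $q_0$ such that for every prime power $q\geq q_0$
and every $\ell\in\F_q\setminus\{2\}$, the generating points of
$X_\ell$ form a single $\Lambda$-orbit.
\end{Theorem}

We have not computed $q_0$, so Conjecture~\ref{c:MW} remains open for
a finite set of $q$. For the Markoff equation there are no exceptions.

\begin{Theorem}\label{markoff}
Conjecture~\ref{c:Ba} holds for every prime $p$.
\end{Theorem}

The surface $X_\ell$ is fibered in conics, and an element of $\Lambda$
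rotates each conic. This rotation may have very small order, which is
the difficulty in~\cite{BGS}. Our idea is to let the absolute Galois
group supply more rotations. It permutes the $\Lambda$-orbits, and we
show that it rotates each conic by a quotient of Gauss sums. By the
theorems of Stickelberger and Weil, these quotients usually generate a
large group.

The use of the conics and the final appeal to Weil's bound follow
\cite{BGS}. The view of Nielsen classes as components of moduli spaces
of covers of elliptic curves is that of Chen~\cite{Ch}. Our Gauss sums
are the finite field analogue of the Gamma factors in Jimbo's
asymptotic formula for Painlev\'e~VI~\cite{J}, and the intersection of
a curve with its Frobenius twist in Step~3 is in the spirit
of~\cite{SV}.

Section~2 collects the results that we quote. Theorem~\ref{traces} is
proved in Section~3, and Theorems~\ref{main} and~\ref{markoff} in
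Section~4. Theorem~\ref{markoff} needs only Step~1 of Section~3.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}

\subsection{Traces and subgroups}\label{s:traces}
Throughout, $q=p^e$ and $\ell\in\F_q\setminus\{2\}$. We write
$\ell=\eta+\eta^{-1}$ with $\eta\in\F_{q^2}$.

A pair in $\SL(2,\overline\F_p)$ is irreducible if and only if its
commutator has trace different from $2$, and then its three traces
determine it up to conjugacy. Every point of $X_\ell$ comes from a
pair in $\SL(2,q)$, which is unique up to conjugation by $\GL(2,q)$
(see~\cite{Mac,MW}). The automorphisms $(A,B)\mapsto(A,BA)$ and
$(A,B)\mapsto(B,(AB)^{-1})$ lie in $\Lambda$. They act as
\[
 \tau:(x,y,z)\mapsto(x,z,xz-y)
\]
and as the \emph{cyclic shift} $(x,y,z)\mapsto(y,z,x)$.

By Dickson's classification~\cite{D}, an absolutely irreducible proper
subgroup of $\SL(2,q)$ has at least one of three properties: it
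normalizes a torus, its elements have order at most $10$, or the
squares of its traces lie in a proper subfield. In the first case two
of $x,y,z$ vanish. This gives the following.

\begin{prop}\label{dickson}
There is a set of $O(\sqrt q)$ elements of $\F_q$ such that
$(x,y,z)\in X_\ell$ is generating whenever $xy\neq0$ and $x$ is not in
this set.
\end{prop}

We also use the classification of finite orbits in characteristic zero
(\cite{DM}; see \cite[Theorem B]{BGMW}).

\begin{prop}\label{char0}
If the trace triple of an irreducible pair in $\SL(2,\mathbb C)$ has a
finite $\Lambda$-orbit, then the pair generates a finite group or
preserves a pair of lines.
\end{prop}

\subsection{Conics}\label{s:conics}
Call $x\in\F_q$ \emph{regular} if $x^2\neq4$ and $x^2\neq\ell+2$. At
most four elements are not regular. Write $x=\zeta+\zeta^{-1}$. We
call $\zeta$ an \emph{eigenvalue} of $x$. Let $C_x$ be the set of
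points of $X_\ell$ with first coordinate $x$. If $x^2\ne4$, the
substitution
\[
 y=U+V,\qquad z=\zeta U+\zeta^{-1}V
\]
turns the equation of $C_x$ into
\begin{equation}\label{e:kappa}
 UV=\kappa(x),\qquad\text{where }\kappa(x)=1-\frac{\ell-2}{x^2-4}.
\end{equation}
If $A=\diag(\zeta,\zeta^{-1})$, then $U$ and $V$ are the diagonal
entries of $B$. The map $\tau$ sends $(U,V)$ to $(\zeta U,\zeta^{-1}V)$.

Let $x$ be regular, so that $\kappa(x)\neq0,1$. Let $T_x$ be $\F_q^*$
if $\zeta\in\F_q$, and the group of elements of norm one in
$\F_{q^2}$ otherwise. Then $T_x$ acts simply transitively on $C_x$ by
the \emph{rotations} $(U,V)\mapsto(hU,h^{-1}V)$. Call a regular $x$
\emph{primitive} if $\zeta$ generates $\F_q^*$. In this case $C_x$ is
a single orbit of $\tau$.

For $\kappa\neq0,1$, let $Z_\kappa\subset\Gm^2$ be the curve
\[
 U+\kappa U^{-1}=\xi+\xi^{-1}.
\]

\begin{lemma}\label{curve}
The following hold over $\overline\F_p$.
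\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $Z_\kappa$ is irreducible. It has four places at infinity, at
which the orders of $(U,\xi)$ are $(\pm1,\pm1)$. For odd $p$ it is not
rational.
\item The translate $(\gamma,\gamma')Z_\kappa$ equals $Z_{\kappa'}$ if
and only if $\gamma=\gamma'=\pm1$ and $\kappa=\kappa'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Newton polygon shows that a factorization of
$U^2\xi+\kappa\xi-U\xi^2-U$ must have the form $(U\xi-c)(U-c'\xi)$.
This forces $\kappa=1$. The four places are given by Hensel's lemma.
For odd $p$, the function field contains a square root of
$(y^2-4)(y^2-4\kappa)$, where $y=\xi+\xi^{-1}$, so the genus is
positive. Part (b) follows by comparing coefficients.
\end{proof}

\subsection{The Tate curve}\label{s:tate}
Let $E$ be the Tate curve over $\Q((\mathsf t))$, and let $\Omega$ be
the field of Puiseux series in $\mathsf t$ over $\overline\Q$. The
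group $G_\Q=\Gal(\overline\Q/\Q)$ acts on $\Omega$ through the
coefficients.

Let $\cP=\mathbb P^1\setminus\{0,1,\infty\}$, with coordinate $s$. For
a local system $\cV$ on $\cP_{\overline\Q}$, write $\cV_0$ and
$\cV_\infty$ for its fibers at the tangential base points defined by
the parameters $s$ and $1/s$. Write $g_0$ and $g_\infty$ for the
positively oriented local monodromies on these fibers. The next
proposition says that $E\setminus\{O\}$ is obtained from $\cP$ by
joining $0$ to $\infty$, and that this can be done over $\Q$. It is
due to Ihara and Nakamura (\cite{IN}; see~\cite[\S3]{N} for the Tate
curve).

\begin{prop}\label{tate}
Local systems with finite monodromy on $E_\Omega\setminus\{O\}$ are
equivalent to pairs $(\cV,\phi)$, where $\cV$ is a local system with
finite monodromy on $\cP_{\overline\Q}$ and $\phi:\cV_0\to\cV_\infty$
is an isomorphism with $\phi g_0=g_\infty^{-1}\phi$. The equivalence
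commutes with the action of $G_\Q$.

Let $\pi$ denote transport along a fixed simple path from the first
base point to the second. Then $A=g_0$ and $B=\pi^{-1}\phi$ are the
monodromies of a basis of the topological fundamental group $F_2$, and
$[A,B]^{\pm1}$ is the monodromy around $s=1$.
\end{prop}

In particular, $\pi_1(E_\Omega\setminus\{O\})=\widehat F_2$. The outer
action of $G_\Q$ on $\widehat F_2$ factors through the fundamental
group of the moduli stack $\mathcal M_{1,1}$ over $\Q$. The geometric
fundamental group of this stack is a normal subgroup, and its image in
$\Out(\widehat F_2)$ is the closure of $\Lambda$ (see~\cite{Ch}). So
$G_\Q$ normalizes the closure of $\Lambda$.

Put $N=q^2-1$ if $q$ is even and $N=2(q^2-1)$ if $q$ is odd. Let
$K=\Q(\mu_N)$ and $G_K=\Gal(\overline\Q/K)$. The field $K$ is
unramified at $p$. Precomposition with an automorphism of
$\widehat F_2$ does not change the image of a representation. Also, a
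Galois element raises the loop around $O$, up to conjugacy, to the
power given by the cyclotomic character. Since $\eta^N=1$, the group
$G_K$ preserves $\ell$. We conclude:

\begin{corr}\label{galois}
The group $G_K$ acts on $X_\ell$. It preserves the set of generating
points, and it permutes the $\Lambda$-orbits.
\end{corr}

Let $\Lambda^*$ be the group of permutations of $X_\ell$ generated by
$\Lambda$ and $G_K$.

\subsection{Gauss sums}
Fix embeddings of $\overline\Q$ in $\mathbb C$ and in
$\overline\Q_p$. The second defines a prime $\fp$ of $K$ above $p$.

Let $k$ be a finite field of characteristic different from $p$, with a
non-trivial additive character $\psi$. For a character $\chi$ of
$k^*$, let $\cL_\chi$ be its Kummer sheaf, and let
$g(\chi)=-\sum_{s\in k^*}\chi(s)\psi(s)$. Call $\chi$ \emph{even} if
$\chi(-1)=1$. We have $g(1)=1$, and $g(\chi)g(\chi^{-1})=|k|$ for even
$\chi\neq1$. We need the hypergeometric sheaves of rank two
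\cite[\S8.2 and Theorem 8.4.2]{K}.

\begin{prop}\label{katz}
Let $\chi_1,\chi_2,\rho_1,\rho_2$ be distinct even characters of
$k^*$. There is a $\overline\Q_p$-sheaf $\cH$ on $\Gm$ over $k$ with
the following properties.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item It is the middle extension of a tame, geometrically irreducible
local system of rank two on $\cP$. Its local monodromy is that of
$\cL_{\chi_1}\oplus\cL_{\chi_2}$ at $0$, that of
$\cL_{\rho_1}\oplus\cL_{\rho_2}$ at $\infty$, and a pseudo-reflection
at $1$.
\item For every even character $\theta$, the space
$H^1_c(\mathbb G_{m,\bar k},\cH\otimes\cL_\theta)$ has dimension one,
and Frobenius acts on it by
\[
 g(\theta\chi_1)\,g(\theta\chi_2)\,
 g(\theta^{-1}\rho_1^{-1})\,g(\theta^{-1}\rho_2^{-1}).
\]
\end{enumerate}
\end{prop}

For $a\in\R/\Z$, let $\{a\}\in[0,1)$ be its fractional part and
$\|a\|$ its distance from $0$. Define
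\[
 n(a,b)=\{a+b\}+\{a-b\}-2\{a\}\in\{-1,0,1\}.
\]
For $t\in(\Z/N)^*$, let $\sigma_t$ be the automorphism of $K$ that
raises roots of unity to the power $t$. For a prime $\fr\nmid N$ of
$K$, let $\chi_\fr$ be the $N$-th power residue symbol. The following
is a case of Weil's theorem that Jacobi sums are Hecke
characters~\cite{W}.

\begin{prop}\label{weil}
Let $a,b\in\frac1N\Z/\Z$ with $a\neq0,\pm b$. The function
\[
 j(\fr)=\frac{g\bigl(\chi_\fr^{-N(a+b)}\bigr)\,
              g\bigl(\chi_\fr^{-N(a-b)}\bigr)}
             {g\bigl(\chi_\fr^{-Na}\bigr)^2}\in K,
\]
extended multiplicatively to ideals prime to $N$, satisfies
\[
 j\bigl((\gamma)\bigr)=\prod_{t\in(\Z/N)^*}
 \sigma_t^{-1}(\gamma)^{n(ta,tb)}
 \qquad\text{for }\gamma\equiv1\pmod{N^2}.
\]
\end{prop}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{traces}}

In Steps 1--3 we study the orbits of the larger group $\Lambda^*$. We
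return to $\Lambda$ in Step~4.

\subsection{Step 1: The Galois group rotates the conics}
Let $x$ be regular. Define $a,b\in\frac1N\Z/\Z$ by requiring that
$e^{2\pi ia}$ and $e^{2\pi ib}$ reduce modulo $\fp$ to $\zeta^2$ and
$\eta$. Since $x$ is regular and $\ell\neq2$, we have $a\neq0,\pm b$
and $b\neq0$.

\begin{lemma}\label{rotation}
There is a homomorphism $J:G_K\to T_x$ such that each $\sigma\in G_K$
preserves $C_x$ and acts on it as the rotation by $J(\sigma)$.
\end{lemma}

\begin{proof}
Let $(\cV,\phi)$ correspond to a point of $C_x$. The local system
$\cV$ has trivial determinant, and its local monodromies at
$0,1,\infty$ have traces $x,\ell,x$. It is irreducible, because
\[
 2x^2+\ell^2-x^2\ell-4=(\ell-2)(\ell+2-x^2)\neq0.
\]
So these traces determine $\cV$ up to isomorphism. In particular,
$\cV$ does not depend on the point of $C_x$.

Let $\sigma\in G_K$. As $\zeta^N=\eta^N=1$, the conjugate $\sigma\cV$
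has the same three traces, so it is isomorphic to $\cV$. The
isomorphism is unique up to a scalar. It gives automorphisms
$\sigma_0$ of $\cV_0$ and $\sigma_\infty$ of $\cV_\infty$, defined up
to a common scalar. They commute with $g_0$ and $g_\infty$
respectively, because these have order dividing $N$. By
Proposition~\ref{tate}, $\sigma$ sends $(\cV,\phi)$ to
$(\cV,\sigma_\infty\phi\sigma_0^{-1})$. Hence it keeps $A$ and
replaces $B$ by $B\delta$, where
$\delta=\phi^{-1}\sigma_\infty\phi\sigma_0^{-1}$.

The map $\delta$ commutes with $A=\diag(\zeta,\zeta^{-1})$, and it has
determinant one since the new pair lies in $\SL_2$. Thus
$\delta=\diag(J,J^{-1})$ with
\begin{equation}\label{e:ratio}
 J=J(\sigma)=\lambda_\infty/\lambda_0 .
\end{equation}
Here $\lambda_0$ is the eigenvalue of $\sigma_0$ on the
$\zeta$-eigenline of $g_0$, and $\lambda_\infty$ is the eigenvalue of
$\sigma_\infty$ on the $\zeta^{-1}$-eigenline of $g_\infty$. This ratio
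is independent of $\phi$ and multiplicative in $\sigma$. The diagonal
entries of $B\delta$ are $JU$ and $J^{-1}V$. Finally $J\in T_x$,
because the new point lies in $C_x$.
\end{proof}

\begin{lemma}\label{gauss}
For every prime $\fr\nmid pN$ of $K$, the reduction of $j(\fr)$ modulo
$\fp$ lies in $J(G_K)$.
\end{lemma}

\begin{proof}
Let $k$ be the residue field of $\fr$. Let $\alpha$ and $\beta$ be the
powers of $\chi_\fr$ for which the local monodromies of $\cL_\alpha$
and $\cL_\beta$ at $0$ reduce to $\zeta$ and $\eta$. They are even, by
the choice of $N$. We have
$(\alpha^2,\beta)=(\chi_\fr^{Na},\chi_\fr^{Nb})^{\pm1}$, where the sign
depends on conventions. Changing this sign, or exchanging arithmetic
and geometric Frobenius, will only invert the result.

Apply Proposition~\ref{katz} to
\[
 (\chi_1,\chi_2)=(\alpha,\alpha^{-1}),\qquad
 (\rho_1,\rho_2)=(\alpha\beta,\alpha^{-1}\beta).
\]
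These characters are distinct because $a\neq0,\pm b$ and $b\neq0$. Put
$\cH'=\cH\otimes\cL_{\beta^{-1}}(1-s)$ on $\cP$. Its local characters
are $\alpha^{\pm1}$ at $0$ and at $\infty$, and $\beta^{\pm1}$ at $1$.
So the reduction modulo $p$ of a lattice in $\cH'$ has geometrically
trivial determinant and local traces $x,\ell,x$. Therefore it
corresponds to $\cV$ under the specialization map of tame fundamental
groups. Specialization is compatible with the decomposition group of
$\fr$ and with the two tangential base points, which are defined over
$\Z$. The eigenlines are compatible with reduction modulo $p$, since
$\zeta\neq\zeta^{-1}$. Hence, for a Frobenius element $\sigma$ at
$\fr$, we may compute~\eqref{e:ratio} from $\cH'$.

The two eigenlines in~\eqref{e:ratio} are those on which $\cH'$ has
the local monodromy of $\cL_\alpha(s)$. Frobenius acts trivially on
the fibers of $\cL_\chi(s)$ at both base points. The same holds for
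$\cL_{\beta^{-1}}(1-s)$, as $\beta$ is even. So $\lambda_0$ is the
eigenvalue of Frobenius on the inertia invariants of
$\cH\otimes\cL_{\alpha^{-1}}$ at $0$. Likewise $\lambda_\infty$ is its
eigenvalue on the inertia invariants of
$\cH\otimes\cL_{(\alpha\beta)^{-1}}$ at $\infty$.

Let $\mathcal F$ be either of these two sheaves, and let $\iota$ be
the inclusion of $\Gm$ in $\mathbb P^1$. By irreducibility,
$\iota_*\mathcal F$ has no global sections over $\bar k$. The exact
sequence of the pair $\iota_!\mathcal F\subset\iota_*\mathcal F$
therefore embeds the inertia invariants at $0$ and at $\infty$ in
$H^1_c(\mathbb G_{m,\bar k},\mathcal F)$. This space has dimension
one, so Proposition~\ref{katz}(b) gives
\[
 \lambda_0=g(\alpha^{-2})\,g(\beta^{-1})\,g(\alpha^2\beta^{-1}),\qquad
 \lambda_\infty=g(\beta^{-1})\,g(\alpha^{-2}\beta^{-1})\,g(\alpha^2).
\]
Using $g(\chi)g(\chi^{-1})=|k|$, we obtain
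\[
 \frac{\lambda_\infty}{\lambda_0}
 =\frac{g(\alpha^2)^2}{g(\alpha^2\beta)\,g(\alpha^2\beta^{-1})}
 =j(\fr)^{\pm1}. \qedhere
\]
\end{proof}

Define the \emph{rotation group} of $x$ to be
\[
 H_x=\langle\zeta,J(G_K)\rangle\leq T_x .
\]
Each $H_x$-orbit on $C_x$ lies in a single $\Lambda^*$-orbit. To
estimate $|H_x|$ we introduce the real number
\[
 \Phi(a,b)=\sum_{i\geq1}\frac{n(p^ia,p^ib)}{p^i}.
\]

\begin{corr}\label{denominator}
For every $t\in(\Z/N)^*$, the number $|H_x|\cdot\Phi(ta,tb)$ is an
integer.
\end{corr}

\begin{proof}
Let $f$ be the order of $p$ modulo $N$, so that the residue field of
$\fp$ is $\F_{p^f}$. Choose an algebraic integer
$\gamma\equiv1\pmod{N^2}$ in $K$ such that $\sigma_t^{-1}(\gamma)$ is
congruent to a generator $c$ of $\F_{p^f}^*$ modulo $\fp$, and to $1$
modulo the other primes above $p$. Modulo $\fp$ we then have
$\sigma_{tp^i}^{-1}(\gamma)=c^{p^{f-i}}$ for $1\leq i\leq f$, and all
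the other conjugates of $\gamma$ equal $1$. By
Proposition~\ref{weil} and Lemma~\ref{gauss}, $H_x$ contains $c^m$,
where
\[
 m=\sum_{i=1}^f n(p^ita,p^itb)\,p^{f-i}=(p^f-1)\,\Phi(ta,tb).
\]
Hence $p^f-1$ divides $m|H_x|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Step 2: A bound on the rotation group forces a relation}
In this step we show that if $|H_x|\leq D$, then $\zeta$ satisfies one
of a short list of equations. We begin with a standard form of
Kronecker's theorem.

\begin{lemma}\label{kronecker}
Let $R$ be a large integer, let $r\leq4$, let $\Sigma$ be a finite
subgroup of $(\R/\Z)^r$, and let $\theta\in(\R/\Z)^r$. Suppose that
every integer vector with entries in $[-R,R]$ that annihilates
$\Sigma$ also annihilates $\theta$. Then some point of $\Sigma$ is
within $R^{-1/3}$ of $\theta$ in every coordinate.
\end{lemma}

\begin{proof}
The function $F(v)=\prod_i\cos^{2R}(\pi v_i)$ has non-negative Fourier
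coefficients, supported in $[-R,R]^r$. Its constant term is at least
$(2R+1)^{-r}$. By the hypothesis, the average of $F(v-\theta)$ over
$v\in\Sigma$ is at least this constant term. But
$F(v)\leq\exp(-R^{1/3})$ if some $\|v_i\|\geq R^{-1/3}$.
\end{proof}

\begin{lemma}\label{relation}
For every $\varepsilon>0$ the following holds for all sufficiently
large $D$. Let $p$ be a prime. Let $a,b\in\Q/\Z$ generate a group of
order $M$ prime to $p$, with $b\neq0$. Suppose that there is a positive
integer $d\leq D$, prime to $p$, such that $d\,\Phi(ta,tb)\in\Z$ for all
$t$ prime to $M$. Then
\begin{equation}\label{e:relation}
 (u+vQ)\,a=(w'+wQ)\,b\qquad\text{and}\qquad u+vQ\neq0
\end{equation}
for some integers $u,v,w,w'$ of absolute value at most $D^\varepsilon$
and some power $Q$ of $p$ with $1\leq Q\leq D^{1+\varepsilon}$.
\end{lemma}

\begin{proof}
Suppose that there is a sequence of counterexamples with $D\to\infty$.
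Passing to a subsequence, we may assume that $p$ is constant or tends
to infinity, and that $b$ is constant or its order tends to infinity.
We will find an alternating sum of values of $\Phi$ whose first term
is not an integer and whose next terms vanish for a long stretch.

\emph{Parameters.}
Put $R=\lfloor D^{\varepsilon/2}\rfloor$ and $P=R^{1/6}$. Fix
$\nu\geq2$ such that $P^\nu\geq2^{\nu+1}D$ for large $D$. Let $L\geq0$
be the largest integer with $p^L\leq2^{\nu+1}D$. Partition
$\{1,\dots,L\}$ into the possibly empty intervals
\[
 I_k=\{1\leq i\leq L:\ P^{k-1}<p^i\leq P^k\},\qquad 1\leq k\leq\nu .
\]
If $I_k$ is non-empty, put $Q_k=p^{\min I_k}$. Fix a positive integer
$W$ that is divisible by all primes up to $4^{\nu+1}$, and also by
$\ord(b)$ if $b$ is constant.

Put $b_0=b$ if $b$ is constant, and let $b_0$ be irrational otherwise.
The function $n$ is locally constant at $(a',b_0)$ whenever $a'$ is
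not in $\Delta=\{0,b_0,-b_0\}$. Fix $0<s<1/(4\nu)$ so small that $b_0$
is the only point of $\Delta$ within $\nu s$ of $b_0$. If $p$ is
constant, we require also that no point of $\Delta$ is within $\nu s$
of $b_0+1/p$. This is possible, since $b_0$ is irrational or has order
prime to $p$.

\emph{The shifts.}
Choose $s_k\in\R/\Z$ as follows, so that $Q_ks_k=0$ whenever $I_k$ is
non-empty. If $p$ is constant, then $Q_1=p$, and we take $s_1=1/p$. In
all other cases $Q_k\to\infty$ or $I_k$ is empty, and we take
$s_k\to s$.

We apply Lemma~\ref{kronecker} to the group generated by
$W(a,b,Q_ka,Q_kb)$ and the point $(s_k,0,0,0)$. If $I_k$ is empty we
omit the last two coordinates, and $v=w=0$ below. Suppose that a vector
$(u,w',v,w)$ with entries in $[-R,R]$ annihilates this group.
Since~\eqref{e:relation} has no solution, $u+vQ_k=0$, and so $us_k=0$.
The lemma now gives $h_k\in W\Z$ with
\begin{equation}\label{e:shifts}
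 \|h_ka-s_k\|,\quad\|h_kb\|,\quad\|h_kQ_ka\|,\quad\|h_kQ_kb\|
 \ \leq\ R^{-1/3}.
\end{equation}
For $S\subseteq\{1,\dots,\nu\}$, put $h_S=\sum_{k\in S}h_k$.

\emph{A random unit.}
Choose $t$ uniformly among the residues modulo $MW$ such that
$t\equiv1\pmod W$ and every $t+h_S$ is prime to $M$. The components of
$t$ at different primes are independent. At a prime $r\nmid W$, at most
$2^\nu$ residues modulo $r$ are excluded. We claim that
\begin{equation}\label{e:fourier}
 \bigl|\mathbb E\,e^{2\pi itc}\bigr|\leq(W/\ord c)^{1/2}
 \qquad\text{for all }c\in\langle a,b\rangle .
\end{equation}
Indeed, the expectation is a product over the prime powers $r^m$ that
exactly divide $\ord c$. If $r\mid W$, the factor vanishes unless
$r^m\mid W$. If $r\nmid W$, it vanishes for $m\geq2$, and for $m=1$ it
is at most $2^\nu/(r-2^\nu)\leq r^{-1/2}$ in absolute value. This
proves~\eqref{e:fourier}. By the Erd\H{o}s--Tur\'an inequality, $tc$
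lies in a given arc of length $\delta$ with probability
$O(\delta+(\ord c)^{-1/3})$.

Consider the integers
\[
 c_i=\sum_S(-1)^{|S|}\,n\bigl(p^i(t+h_S)a,\ p^i(t+h_S)b\bigr),
 \qquad i\geq0 .
\]

\emph{With probability $1-o(1)$, we have $c_1=\dots=c_L=0$.}
Let $i\in I_k$, and let $c$ be one of $p^ia$, $p^i(a+b)$, $p^i(a-b)$.
By~\eqref{e:shifts}, $\|h_kc\|\leq\delta$, where $\delta=2R^{-1/6}$.
Either $h_kc=0$ or $\ord c\geq1/\delta$. In the second case, the
probability that $\|(t+h_S)c\|\leq\delta$ for some $S$ is
$O(\delta^{1/3})$. There are only $O(\log D)$ pairs $(i,c)$. So, with
probability $1-o(1)$, adding $h_k$ to $t+h_S$ changes each of the three
fractional parts in the $i$-th sum by at most $\delta$, for all $k$,
all $i\in I_k$ and all $S$. Since $n$ takes integer values, it does not
change. Hence, for $k\notin S$, the terms $S$ and $S\cup\{k\}$ of $c_i$
cancel.

\emph{With probability bounded away from zero, we have $p\nmid c_0$.}
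As~\eqref{e:relation} has no solution, the order of $ua+wb$ tends to
infinity for all fixed integers $u\neq0$ and $w$.
By~\eqref{e:fourier}, the point $(ta,tb)$ becomes equidistributed. The
limit is uniform on $(\R/\Z)\times\{b_0\}$ if $b$ is constant, and on
$(\R/\Z)^2$ otherwise. So with probability bounded away from zero it
lies in a fixed, very small neighborhood of $(b_0-s/2,\,b_0)$.

Suppose that it does. If $p$ is constant, then the values of $n$ in
$c_0$ for the sets $S$ containing $1$ are all equal, so these terms
cancel. Among the other terms, the first argument of $n$ is just before
$b_0$ for $S=\emptyset$, and just after $b_0$ for $S\neq\emptyset$.
Therefore $c_0$ is the amount by which $n(\cdot,b_0)$ drops at $b_0$.
This is $1$ if $2b_0\neq0$, and $2$ if $b_0=1/2$. In the latter case
$p$ is odd. So $p\nmid c_0$.

\emph{Conclusion.}
Choose $t$ with both properties. Apply the hypothesis to the units
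$p^{-1}(t+h_S)$ modulo $M$, and take the alternating sum. We find that
\[
 \frac{dc_0}{p}+d\sum_{i>L}\frac{c_i}{p^{i+1}}
\]
is an integer. The first term is at distance at least $1/p$ from $\Z$.
Since $|c_i|\leq2^\nu$, the second has absolute value at most
$2^{\nu+1}Dp^{-L-2}<1/p$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Step 3: Finding a large rotation group}
Let $\cO$ be the $\Lambda^*$-orbit of a generating point, and let $\cT$
be the set of first coordinates of its points. Because of the cyclic
shift, $\cT$ contains all the coordinates of all the points of $\cO$.
Let $D$ be the maximum of $|H_x|$ over the regular $x\in\cT$, with
$D=1$ if there are none. We show that $D\geq q^{1-o(1)}$, uniformly in
$\ell$ and $\cO$.

\begin{lemma}\label{unbounded}
$D$ tends to infinity with $q$.
\end{lemma}

\begin{proof}
Suppose that $D$ is bounded along a sequence with $q\to\infty$. The
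eigenvalues of the regular elements of $\cT$ have order at most $D$,
so $|\cT|$ and $|\cO|$ are bounded. Let $(x,y,z)\in\cO$ with
$x^2\neq4$. Then $(U,V)\neq(0,0)$, since a point with $y=z=0$ is not
generating. So its $\tau$-orbit has $\ord\zeta$ elements. Thus all the
elements of $\cT$ have eigenvalues of bounded order. As
$\F_q=\F_p(x,y,z)$, the exponent $e$ is bounded, and so $p\to\infty$.

An ultraproduct of the corresponding pairs is an irreducible pair in
characteristic zero whose trace triple has a finite $\Lambda$-orbit. By
Proposition~\ref{char0}, it generates a finite group or preserves a
pair of lines. Both are first-order conditions. So infinitely many of
the original pairs generate a group of bounded order or preserve a
pair of lines, whereas they generate $\SL(2,q)$.
\end{proof}

For the rest of this step, a quantity is \emph{small} if its absolute
value is at most $D^{o(1)}$, and \emph{many} means at least
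$D^{1-o(1)}$. We write $Q\approx D$ for $Q=D^{1+o(1)}$. All these
estimates are uniform.

Apply Corollary~\ref{denominator} and Lemma~\ref{relation}, with
$\varepsilon$ tending to zero slowly. They show that an eigenvalue
$\xi$ of any regular element of $\cT$ satisfies an equation
\begin{equation}\label{e:list}
 \xi^{u+vQ}=c,\qquad u+vQ\neq0,
\end{equation}
where $u,v$ are small integers and $Q\leq D^{1+o(1)}$ is a power of
$p$. The quadruple $(u,v,Q,c)$ comes from a list of small length, since
$c=\eta^{w'+wQ}$ with $w,w'$ small.

Suppose that an equation~\eqref{e:list} has many solutions. Then
$v\neq0$ and $Q\approx D$. Moreover $u\neq0$, because
$\xi\mapsto\xi^{vQ}$ is at most $|v|$-to-one in characteristic $p$.

\begin{lemma}\label{popular}
There are a set $\mathcal S$ of many regular elements of $\cT$ and a
group $H$ of order $\approx D$, such that $H\leq\langle\zeta\rangle$
for the eigenvalue $\zeta$ of every $x\in\mathcal S$. The order of $H$
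divides $u+vQ$, where $u,v$ are small and non-zero, and $Q\approx D$ is
a power of $p$.
\end{lemma}

\begin{proof}
Take a regular $x\in\cT$ with $|H_x|=D$. The second coordinates of an
$H_x$-orbit in $C_x\cap\cO$ take at least $D/2$ values. So many regular
elements of $\cT$ have eigenvalues satisfying one and the same
equation~\eqref{e:list}. Let $\xi_0$ be one of these eigenvalues. Their
orders all divide the integer $|u+vQ|\ord\xi_0\leq D^3$, which has a
small number of divisors. Hence many of them have the same order
$m\leq D$, and each of these generates $\mu_m$. They lie in one coset of
$H=\{h\in\mu_m:h^{u+vQ}=1\}$, so $|H|\approx D$.
\end{proof}

\begin{lemma}\label{frobenius}
Let $x\in\mathcal S$ have eigenvalue $\zeta$, and put
$\kappa=\kappa(x)$. There are a power $Q\approx D$ of $p$ and signs
$\epsilon,\gamma\in\{\pm1\}$ such that the following hold.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
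\item $\kappa^Q=\kappa$.
\item $\omega=\zeta^{Q-\epsilon}$ has small order.
\item For some point of $C_x\cap\cO$, the pair $(U^Q,V^Q)$ equals
$\gamma(U,V)$ if $\epsilon=1$, and $\gamma(V,U)$ if $\epsilon=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an $H$-orbit in $C_x\cap\cO$. On it $U^{u+vQ}$ is constant,
with $u,v,Q$ as in Lemma~\ref{popular}. For each of its points write
$y=\xi+\xi^{-1}$, so that $(U,\xi)\in Z_\kappa$. For many of these
points $y$ is regular and $\xi$ satisfies the same equation
$\xi^{u'+v'Q'}=c'$ from the list. Hence $u'v'\neq0$ and $Q'\approx D$.

Put $Q_1=\min(Q,Q')$. The ratio of $Q$ and $Q'$ is small. Raising the
two equations to small powers, we obtain many points of $Z_\kappa$
with
\begin{equation}\label{e:twist}
 U^m=c_1\,(U^{Q_1})^{n_1},\qquad \xi^m=c_2\,(\xi^{Q_1})^{n_2},
\end{equation}
where $m=2|uu'|$, and $n_1,n_2$ are small, even and non-zero.

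The point $(U^{Q_1},\xi^{Q_1})$ lies on $Z_{\kappa'}$, where
$\kappa'=\kappa^{Q_1}$. Let $Y$ be the image of $Z_\kappa$ under
$(U,\xi)\mapsto(U^m,\xi^m)$. Let $Y'$ be the image of $Z_{\kappa'}$
under $(U,\xi)\mapsto(c_1U^{n_1},c_2\xi^{n_2})$. These are irreducible
curves of small degree, and they have many common points. By
B\'ezout's theorem, $Y=Y'$.

At a place at infinity, the ratio of the orders of the two coordinates
is $\pm1$ on $Y$ and $\pm n_1/n_2$ on $Y'$. So $|n_1|=|n_2|$. Call this
number $m_1$. The curve $Z_{\kappa'}$ is invariant under
$U\mapsto\kappa'/U$ and under $\xi\mapsto1/\xi$. Therefore $Y'$ is a
translate of the image of $Z_{\kappa'}$ under the $m_1$-th power map.

We now compare degrees. Write $m=p^im'$ with $p\nmid m'$. The map
$Z_\kappa\to Y$ has inseparable degree $p^i$. Its separable degree is
the order of the stabilizer of $Z_\kappa$ in $\mu_{m'}^2$. By
Lemma~\ref{curve}(b) this order is $s=2$ for odd $p$, as $m$ is even,
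and $s=1$ for $p=2$. The function $U^m$ has degree $2m$ on $Z_\kappa$,
so the first coordinate has degree $2m'/s$ on $Y$. The same computation
applies to $Y'$. We conclude that $m$ and $m_1$ have the same part
prime to $p$.

From now on let $Q=Q_1m_1/m$. This is a power of $p$, and
$Q\approx D$. Let $\epsilon$ and $\epsilon'$ be the signs of $n_1$ and
$n_2$. Put $\tilde U=U$ if $\epsilon=1$ and $\tilde U=V=\kappa/U$ if
$\epsilon=-1$, and put $\tilde\xi=\xi^{\epsilon'}$. Then
$(\tilde U,\tilde\xi)\in Z_\kappa$. By~\eqref{e:twist}, the $m$-th
powers of $U^Q/\tilde U$ and $\xi^Q/\tilde\xi$ are constant. Hence there
are $\gamma,\gamma'$ such that
\[
 U^Q=\gamma\tilde U,\qquad \xi^Q=\gamma'\tilde\xi
\]
for many of our points. So $(\gamma,\gamma')Z_\kappa$ and
$Z_{\kappa^Q}$ have many common points, and they coincide. By
Lemma~\ref{curve}(b), $\gamma=\pm1$ and $\kappa^Q=\kappa$. This gives
(i), and also (iii), since $UV=\kappa$.

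Finally, the ratios of the coordinates $U$ of these points give many
elements $h\in\langle\zeta\rangle$ with $h^{Q-\epsilon}=1$. As
$\ord\zeta\leq D$, we obtain (ii).
\end{proof}

\begin{corr}\label{large}
If $q$ is sufficiently large, then $D\geq q^{3/4}$.
\end{corr}

\begin{proof}
As $x$ ranges over $\mathcal S$, the triple $(Q,\epsilon,\omega)$ of
Lemma~\ref{frobenius} takes a small number of values. So it is the same
for many $x$. For these $x$ we have $\zeta^Q=\omega\zeta^\epsilon$, and
$\kappa(x)^Q=\kappa(x)$ becomes, by~\eqref{e:kappa},
\[
 (\ell-2)^Q\,(\zeta-\zeta^{-1})^2
 =(\ell-2)\,(\omega\zeta^\epsilon-\omega^{-1}\zeta^{-\epsilon})^2 .
\]
This holds for more than four values of $\zeta$, hence identically.
Substituting $\zeta=1$ gives $\omega=\pm1$.

Take one such $x$, and the point given by Lemma~\ref{frobenius}(iii).
It satisfies
\[
 (x^Q,y^Q,z^Q)=(\omega x,\ \gamma y,\ \omega\gamma z).
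\]
Let $(A,B)$ be a corresponding pair. Raising the matrix entries to the
power $Q$ produces a pair with the same traces as $(\omega A,\gamma B)$,
so these two pairs are conjugate. Since $A$ and $B$ generate
$\SL(2,q)$, it follows that $(\tr g)^Q=\pm\tr g$ for all
$g\in\SL(2,q)$. Every element of $\F_q$ is a trace, so
$q\leq2Q=D^{1+o(1)}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Step 4: Connecting to a primitive conic}
The next two lemmas adapt the end game of~\cite{BGS} to arbitrary
finite fields. We use Weil's bound: a tame character sum that is
geometrically non-trivial, on a geometrically irreducible curve of
bounded degree, is $O(\sqrt q)$. We also use the expansion of the
indicator function of the generators of $\F_q^*$ in multiplicative
characters. The trivial character has coefficient
$\varphi(q-1)/(q-1)=q^{-o(1)}$, and the absolute values of all the
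coefficients add up to $q^{o(1)}$.

\begin{lemma}\label{meet}
Let $q$ be large, let $x$ be regular, and let $H\leq T_x$ have order at
least $q^{3/4}$. Then every $H$-orbit on $C_x$ contains a point whose
second coordinate is primitive.
\end{lemma}

\begin{proof}
Identify $C_x$ with $T_x$ by choosing a point of the orbit. Let $Z$ be
the curve of pairs $(h,\xi)$ with $y(h)=\xi+\xi^{-1}$. It is defined
over $\F_q$, and over $\overline\F_p$ it is $Z_{\kappa(x)}$.

Let $\chi$ and $\chi'$ be characters of $T_x$ and $\F_q^*$, not both
trivial. Geometrically, the sheaf attached to $\chi(h)\chi'(\xi)$ is a
product of Kummer sheaves in $U$ and $\xi$, of the same orders as
$\chi$ and $\chi'$. By Lemma~\ref{curve}(a) it is ramified at some
place at infinity, unless both characters are quadratic. In that case
$p$ is odd, and $U\xi$ has divisor $2(P-P')$ for two distinct places
$P,P'$. Since $Z$ is not rational, $U\xi$ is not a square. So the sheaf
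is always geometrically non-trivial, and the sum of $\chi(h)\chi'(\xi)$
over $Z(\F_q)$ is $O(\sqrt q)$.

Hence the number of points with $h\in H$ and $\xi$ a generator of
$\F_q^*$ is at least $|H|q^{-o(1)}-q^{1/2+o(1)}$. This tends to
infinity, so $y$ is regular at one of these points.
\end{proof}

\begin{lemma}\label{cage}
For large $q$, all the conics $C_x$ with $x$ primitive lie in a single
$\Lambda$-orbit.
\end{lemma}

\begin{proof}
Let $x_1,x_2$ be primitive, and consider the curve
\[
 U_1+\kappa(x_1)U_1^{-1}=U_2+\kappa(x_2)U_2^{-1}=\xi+\xi^{-1}
\]
in $\Gm^3$. By Hensel's lemma it has a branch with
$U_1,U_2\in\xi\,\F_q[[\xi]]$. The component containing this branch is
defined over $\F_q$ and is geometrically irreducible, and $\xi$ has a
simple zero on its smooth model. So Weil's bound applies to
$\chi'(\xi)$ for every character $\chi'\neq1$, and the curve has
$q^{1-o(1)}$ rational points at which $\xi$ generates $\F_q^*$.

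We obtain a primitive $y$ and points $(x_i,y,z_i)\in X_\ell$ for
$i=1,2$. The cyclic shift moves both points into $C_y$. Each of
$C_{x_1}$, $C_{x_2}$ and $C_y$ is a single $\tau$-orbit, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{traces}]
Let $q$ be large. Generating points exist by
Proposition~\ref{dickson}. Let $\cO_0$ be the $\Lambda$-orbit of
Lemma~\ref{cage}. The group $G_K$ permutes the $\Lambda$-orbits, and by
Lemma~\ref{rotation} it preserves each primitive conic. Therefore it
preserves $\cO_0$, and so $\cO_0$ is also an orbit of $\Lambda^*$.

Let $\cO$ be the $\Lambda^*$-orbit of any generating point. By
Corollary~\ref{large} and Lemma~\ref{meet}, it contains a point with a
primitive coordinate. Hence $\cO=\cO_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs of Theorems~\ref{main} and~\ref{markoff}}

\subsection{From traces to pairs}
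Martin~\cite{M} showed that the conjecture for traces implies the
other two. We include the short argument that suffices for large $q$.

\begin{proof}[Proof of Theorem~\ref{main}]
A generating pair of $\SL(2,q)$ has commutator trace $\ell\neq2$, and
every such $\ell$ occurs by Proposition~\ref{dickson}. Fix $\ell$. By
Theorem~\ref{traces} and \S\ref{s:traces}, the generating pairs with
this trace are all Nielsen equivalent up to conjugation by $\GL(2,q)$.
Conjugation by $\SL(2,q)$ is induced by inner automorphisms of $F_2$.
So there is one Nielsen class with trace $\ell$ if $q$ is even. If $q$
is odd there are at most two, and they are exchanged by any matrix of
non-square determinant.

\emph{Case (i): $\ell=-2$ and $q\equiv1\pmod4$.}
The commutator is $-1$ times a non-trivial unipotent element. Such
elements form two conjugacy classes of $\SL(2,q)$. Each is closed under
inversion, and they are exchanged by $\GL(2,q)$. So there are two
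Nielsen classes, and their Higman invariants differ.

\emph{Case (ii): $q$ is odd, and $\ell\neq-2$ or $q\equiv3\pmod4$.}
The point $(x,x,z)$ lies on $X_\ell$ if and only if
$x^2(2-z)=\ell+2-z^2$. There are at least $q/4-O(\sqrt q)$ values of
$z$ for which $2-z$ and $\ell+2-z^2$ are both non-squares. This follows
from Weil's bound if $\ell\neq-2$, and from the fact that $-1$ is a
non-square if $\ell=-2$. Each such $z$ gives a point $(x,x,z)$ with
$x\neq0$, and each $x$ arises at most twice. By
Proposition~\ref{dickson}, one of these points is generating. Let
$(A,B)$ be a corresponding pair. By the Cayley--Hamilton theorem, the
matrix $A-B^{-1}$ conjugates $(A,B)$ to the Nielsen equivalent pair
$(B,A)$. Its determinant is the non-square $2-z$. So there is only one
Nielsen class.

This proves Conjecture~\ref{c:MW} and gives the number of Nielsen
classes of $\SL(2,q)$. All the lifts of a generating pair of
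$\PSL(2,q)$ have the same commutator, so they are Nielsen equivalent.
Hence the Nielsen classes of the two groups correspond bijectively.
Finally, $\Aut(\PSL(2,q))$ is generated by conjugations from
$\GL(2,q)$ and by the field automorphisms. So the $T_2$-systems
correspond to the orbits of $\Gal(\F_q/\F_p)$ on $\F_q\setminus\{2\}$,
and Burnside's lemma counts these.
\end{proof}

\subsection{The Markoff equation}

\begin{proof}[Proof of Theorem~\ref{markoff}]
The primes $2$ and $3$ are checked by inspection, and the other primes
below $29$ are covered by the computations in~\cite{CL}. Let $p\geq29$.
Multiplying the coordinates by $3$ identifies the solutions with
$X_{-2}$, where $q=p$. The regular elements are those different from
$0$ and $\pm2$, and every non-zero point has a regular coordinate.

Let $x$ be regular. Then $b=1/2$ and $a\neq0,1/2$, so
\[
 n(a,b)=\pm1,\qquad n(-a,b)=-n(a,b).
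\]
If $\zeta\in\F_p$, then $pa=a$ and $\Phi(a,b)=\pm1/(p-1)$. Otherwise
$pa=-a$ and $\Phi(a,b)=\pm1/(p+1)$. In both cases
Corollary~\ref{denominator} gives $H_x=T_x$. So every regular conic lies
in a single $\Lambda^*$-orbit.

Now let $x_1,x_2$ be regular. There is a point $(x_i,y,z_i)\in X_{-2}$
if and only if $f_i(y)=(x_i^2-4)y^2-4x_i^2$ is a square or zero. Let
$\chi$ be the quadratic character of $\F_p$. We have
$\sum_y\chi(f_i(y))=\pm1$. The polynomial $f_1f_2$ is a square if
$x_1^2=x_2^2$, and a squarefree quartic otherwise, so
$\sum_y\chi(f_1f_2(y))\geq-2\sqrt p-1$. Thus the number of $y$ that
serve for both $i=1$ and $i=2$ is at least
\[
 \frac14\sum_y\bigl(1+\chi(f_1(y))\bigr)\bigl(1+\chi(f_2(y))\bigr)
 \geq\frac{p-3-2\sqrt p}{4}>3 .
\]
One such $y$ is regular, and the cyclic shift connects both $C_{x_1}$
and $C_{x_2}$ to $C_y$. Hence $\Lambda^*$ is transitive on the non-zero
points.

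Finally, let $x$ be primitive. The $\Lambda$-orbit that contains $C_x$
is preserved by $G_K$, by Corollary~\ref{galois} and
Lemma~\ref{rotation}. So it is a $\Lambda^*$-orbit, and it consists of
all the non-zero points.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
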